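# Periodic capillary–gravity waves overturn and trap a bubble, for every gravity and depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider irrotational periodic travelling water waves with arbitrary gravity, positive surface tension, and finite or infinite depth. We prove that every continuum bifurcating from flat water contains overhanging waves and reaches a smooth wave whose surface touches itself and encloses a bubble. The main ingredient is a two-sided velocity bound, valid for all physical waves at all speeds.

## 1. Introduction

### The problem and previous results

Computations going back to Schwartz and Vanden-Broeck [SV], Chen and Saffman [CS] and Hogan [Ho] indicate that families of periodic capillary–gravity waves overturn and end in a wave with a trapped bubble. This is the capillary counterpart of Stokes' extreme wave. To my knowledge, the best rigorous results are the following.

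- **Zero gravity.** The explicit families of Crapper [Cr] and Kinnersley [Kin] behave in this way.
- **Sufficiently small gravity.** Overhanging waves were obtained by perturbing Crapper's waves by Akers, Ambrose and Wright [AAW] and de Boeck [dB]. Touching waves were obtained by Córdoba, Enciso and Grubic [CEG].
- **General gravity.** Ambrose, Strauss and Wright [ASW] constructed global continua in infinite depth, and Wahlén and Weber [WW] in finite depth. Self-contact is only one of several alternatives, alongside various forms of blow-up and return to the flat state. These theorems do not show that a continuum ever overhangs.

For the different problem of constant vorticity without surface tension, touching waves are known for small gravity [HW]. Cadiot and Haziot [CH] recently gave a computer-assisted proof of self-contact along a global branch of that problem, for one choice of parameters.

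We prove that for irrotational capillary–gravity waves, self-contact always occurs and blow-up never does.

### Formulation

Let $L$ be the period, $g\ge0$ gravity, and $\sigma>0$ the surface tension divided by the density. Let the velocity potential in the moving frame increase by $cL$ over a period; in deep water, $c$ is the wave speed. Rescale the period to $2\pi$ and put
$$\lambda=\frac{c^2L}{2\pi\sigma},\qquad a=\frac\lambda2,\qquad B=\frac{gL^2}{4\pi^2\sigma}.$$
The normalized complex potential maps the water onto $D=\{\zeta=\alpha+i\beta:-h<\beta<0\}$, where $h\in(0,\infty]$ is the conformal depth. Write the inverse map as $z(\zeta)$, with
$$z'=e^{-u+i\theta},\qquad z=x+iy\ \text{ on }\mathbb R.$$
The fluid speed is $ce^u$, and $\theta|_{\mathbb R}$ is the tangent angle of the surface. Bernoulli's condition reads
$$\theta_\alpha=ae^u-be^{-u}\quad\text{on }\mathbb R,\qquad b=\mu-By,\tag{1}$$
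where $\mu$ is a constant. **Throughout, $B\ge0$ and $h\in(0,\infty]$ are arbitrary and fixed.**

The unknown is $\theta\in X$, the space of real $2\pi$-periodic $H^1$ functions with mean $\langle\theta\rangle=0$. Extend $\theta$ harmonically to $D$, with value $0$ at $\beta=-h$. Choose $u$ so that $u-i\theta$ is holomorphic and $\langle e^{-u+i\theta}\rangle=1$. This is possible because that mean is independent of $\beta$ and is positive at $\beta=-h$. Normalize $z$ by $x(0)=0$ and $\langle yx_\alpha\rangle=0$. Then $z-\zeta$ is periodic and bounded, and $u_\beta=\theta_\alpha$.

A *wave* is a solution $(\theta,\lambda)$ of (1) with $\lambda>0$. We call it

- *physical* if $z$ is injective on $D$;
- *embedded* if $z$ is injective on $\overline D$;
- *touching* if it is physical but not embedded;
- *overhanging* if $x_\alpha<0$ somewhere;
- *symmetric* if $\theta$ is odd.

The bifurcation values of the flat state $\theta=0$ are
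$$\lambda_k=(k+B/k)\tanh kh,\qquad k\ge1.$$
Let $\mathcal S\subset X\times(0,\infty)$ consist of the non-flat physical waves and the points $(0,\lambda_k)$. Let $\mathcal S_e$ be its subset of symmetric embedded waves. Let $\mathcal C_k$ be the connected component of $(0,\lambda_k)$ in $\mathcal S_e$.

### New results

**Theorem 1.** *For every $k\ge1$, the closure of $\mathcal C_k$ is compact and contains a touching wave. There is a continuous path $\Gamma:[0,1]\to\mathcal S$ such that:*

1. *$\Gamma(0)=(0,\lambda_k)$, and $\Gamma(s)\in\mathcal C_k$ for $s<1$.*
2. *$\Gamma(s)$ is overhanging for $s$ near $1$.*
3. *The surface of $\Gamma(1)$ is a smooth regular curve that touches itself tangentially and encloses a bubble of air.*

*If the $\lambda_j$ are pairwise distinct (in deep water, if $B\notin\{2,3,\dots\}$), then by allowing horizontal translates of symmetric waves one can arrange that only $\Gamma(0)$ is flat.*

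The next two theorems assume no symmetry.

**Theorem 2.** *There is $C=C(B,h)$ such that every physical wave satisfies*
$$|u|\le C\ \text{ on }\overline D,\qquad |y|\le C,\qquad |\theta_\alpha|\le C(1+\lambda).$$

**Theorem 3.** *Every connected component of $\mathcal S$ is compact.*

As in [ASW] and [WW], these statements concern connected continua. Branches of different modes can be joined by secondary bifurcations [TJ], and we do not claim that the minimal period is constant along $\Gamma$.

### Method and tools

We start from the key idea of Akers, Ambrose and Sulon [AAS], which builds on [ASW]. Describe the surface by its tangent angle, invert the highest derivative, and apply an "identity plus compact" bifurcation theorem on the open set of embedded curves. We parametrize by the potential, as Levi-Civita did, rather than by arclength. Being physical then means that $z$ is univalent, and univalence together with momentum balance yields the estimates.

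We use the following classical facts, as well as standard elliptic estimates.

**(T1) Bieberbach and Koebe** [Du1]. If $f=\xi+a_2\xi^2+\cdots$ is univalent in the unit disc, then $|a_2|\le2$, and $a_2=2$ only for $\xi/(1-\xi)^2$. These maps form a compact family. Every univalent $f$ in the disc satisfies $|(1-|\xi|^2)f''/f'-2\bar\xi|\le4$. If $f$ is univalent on a domain $O$, then $\operatorname{dist}(f(\xi),\partial f(O))\le4|f'(\xi)|\operatorname{dist}(\xi,\partial O)$.

**(T2) Beurling** [GM]. Start Brownian motion at distance $d$ from the boundary of a simply connected planar domain. It reaches distance $s$ from its starting point before exiting with probability at most $C(d/s)^{1/2}$.

**(T3) Fejér–Riesz** [Du2]. A bounded holomorphic $f$ in the disc satisfies $\int_{-1}^1|f|\,d\xi\le\frac12\int_0^{2\pi}|f(e^{is})|\,ds$.

**(T4) Rabinowitz** [Ra], in the form used in [AAS]. Let $Y$ be a Banach space, and let $G:Y\times\mathbb R\to Y$ be compact and $C^1$, with $G(0,\lambda)=0$. Suppose $0$ is an algebraically simple eigenvalue of $I-G_\theta(0,\lambda_*)$, and that this eigenvalue changes sign as $\lambda$ crosses $\lambda_*$. Let $\mathcal O$ be an open neighbourhood of $(0,\lambda_*)$. Take the component of $(0,\lambda_*)$ in the closure, relative to $\mathcal O$, of the nonzero solutions of $\theta=G(\theta,\lambda)$. If this component is compact, it contains a point $(0,\lambda)$ with $\lambda\ne\lambda_*$.

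**(T5) Łojasiewicz** [Lo]. Semianalytic subsets of $\mathbb R^n$ are locally path connected.

## 2. The fixed-point equation and the geometry of contact

Equation (1) is equivalent to
$$\theta=G(\theta,\lambda):=\partial_\alpha^{-1}\big[ae^u-(\mu-By)e^{-u}\big],\qquad \mu=\frac{\langle ae^u+Bye^{-u}\rangle}{\langle e^{-u}\rangle},$$
where $\partial_\alpha^{-1}$ is the mean-zero primitive. For $s\ge1$, $H^s$ is an algebra. Hence $G:(X\cap H^s)\times\mathbb R\to H^{s+1}$ is real analytic and bounded on bounded sets. So $G$ is compact on $X\times\mathbb R$, waves are smooth, and convergence of waves in $X\times\mathbb R$ implies convergence in $C^\infty$. Also, $G$ preserves the space $X_n$ of odd $2\pi/n$-periodic functions.

At $\theta=0$, the variation $\delta\theta=\sin k\alpha$ gives $\delta u=\coth(kh)\cos k\alpha$, $\delta y=-k^{-1}\cos k\alpha$ and $\delta\mu=0$. Therefore $I-G_\theta(0,\lambda)$ multiplies the $k$th Fourier mode by
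$$\frac{\lambda_k-\lambda}{k\tanh kh}.\tag{2}$$

Let $D^*=\{-2h<\beta<0\}$, so that $D^*=D$ when $h=\infty$.

**Lemma 4.** *Being physical is a closed condition on $\theta\in X$, and being embedded is an open one. For a physical wave, $z$ extends univalently to $D^*$, and $\partial z(D^*)=z(\partial D^*)$. A touching wave overhangs, and its surface touches itself tangentially and encloses a bubble.*

*Proof.* Closedness is Hurwitz's theorem. An embedded $z$ is bi-Lipschitz, because $z'\ne0$, $z-\zeta$ is periodic and bounded, and $z'\to1$ at infinite depth. Small changes of $\theta$ change $z'$ by a uniformly small amount, which gives openness.

A continuous extension of an injective open map cannot send a boundary point into the image of the interior. If $h<\infty$, then $z$ maps the line $\beta=-h$ onto a horizontal line, the bed. Thus $z(D)$ lies above the bed, and the Schwarz reflection of $z$ is univalent on $D^*$. The same observation and properness give $\partial z(D^*)=z(\partial D^*)$. In particular, the surface does not meet the bed.

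For a touching wave, therefore, $z(\alpha_1)=z(\alpha_2)$ for some real $\alpha_1<\alpha_2$. Small half-discs at $\alpha_1$ and $\alpha_2$ have disjoint images, so the two tangents are opposite. Choose such a pair with $\alpha_2-\alpha_1$ minimal. Then $z([\alpha_1,\alpha_2])$ is a Jordan curve disjoint from the connected unbounded set $z(D)$, so it encloses a region free of water. If $x_\alpha\ge0$ held throughout, this Jordan curve would lie in a vertical line, which is impossible. ∎

## 3. Estimates for physical waves

In Sections 3–5 we consider physical waves, and $C$ depends only on $B$ and $h$. Write
$$r=-\beta,\quad r_*=\tfrac14\min(1,h),\quad w=1/z',\quad d=r|z'|,\quad p=r\partial_r\log z'=-ir\frac{z''}{z'}.$$
Thus $\operatorname{Re}p=ru_\beta$. Let $Z$ be a primitive of $w$, and let $\|y\|=\max|y|$.

### Distortion

Apply (T1) in the disc of radius $4r_*$ in $D^*$ tangent to $\mathbb R$ at $\alpha$. With $\xi=1-r/(4r_*)$, it gives $|(1+\xi)p+2\xi|\le4$. Hence
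$$|p+1|\le2+Cr\qquad(r\le2r_*).\tag{3}$$
In particular $|\nabla u|\le C/r$ there. Since $\langle z'\rangle=1$, each horizontal line contains a point where $u\le0$. Thus
$$u(\alpha-ir_*)\le C.\tag{4}$$

If $h<\infty$, (T1) bounds $z''/z'$ for $|\beta+h|<h/2$. On $\beta=-h$, the function $z'$ is positive with mean $1$. So $u$, $\theta$ and their derivatives are bounded on that line. Evaluating $\langle w\rangle$ there gives
$$\nu:=\langle w\rangle\in[1,C].$$
If $h=\infty$, then $\nu=1$. In both cases $\operatorname{Im}Z$ is periodic.

### Harmonic extension

Let $Pf$ be the bounded harmonic function on $D^*$ with data $f|_{\mathbb R}$ on each boundary line. The operator $P$ is positive, fixes constants, and commutes with $\partial_\alpha$. Also $u=Pu$. Put
$$\eta=Py,\qquad V=P(y^2/2).$$
For $r\le2r_*$ we have
$$|f-Pf|\le CMr,\qquad|\nabla(f-Pf)|\le CM,\tag{5}$$
with $M=1$ for $f=z',\,w,\,u_\beta,\,\operatorname{Im}z,\,\operatorname{Im}Z$, and with $M=\|y\|^2$ for $f=V_\beta$.

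Indeed, if $h=\infty$, then $f-Pf=\beta$ for $f=\operatorname{Im}z,\operatorname{Im}Z$, and $f=Pf$ in the other cases. If $h<\infty$, then $f-Pf$ is periodic and harmonic in $D$, vanishes on $\mathbb R$, and has normal derivative $O(M)$ on $\beta=-h$. The maximum principle gives the first bound. Odd reflection across $\mathbb R$ then gives the second.

### Momentum balance

Let $t=e^{i\theta}$ on $\mathbb R$. Multiplying (1) by $it$ gives
$$t_\alpha=ia\bar w-i\mu z'+iByz'.\tag{6}$$
Since $\langle yz'\rangle=0$, taking means shows that $\mu=a\nu$. Set
$$K=a\max_{\mathbb R}e^u,\qquad A=1+a+\sqrt K.$$

**Lemma 5.** *We have $b>0$ on $\mathbb R$, $u_\beta\le K$ in $D$, $y_{\min}\le0\le y_{\max}$, and*
$$a\|y\|+B\|y\|^2+\int_0^{2\pi}|\theta_\alpha|\,d\alpha\le CK.$$

*Proof.* At a highest point of the surface, $y_\alpha=0$, $x_\alpha=\partial_\beta\operatorname{Im}z\ge0$ and $y_{\alpha\alpha}\le0$. Thus $t=1$ and $\theta_\alpha\le0$ there, and (1) gives $b>0$. This is the point where $b$ is smallest, so $b>0$ everywhere. It follows that $u_\beta=\theta_\alpha\le K$ on $\mathbb R$. Since $u_\beta$ vanishes at $\beta=-h$, the bound holds in $D$.

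Take a level $s<y_{\min}$ above the bed. By Green's formula, the area per period of the water above this level is $\int_0^{2\pi}(y-s)x_\alpha\,d\alpha=-2\pi s$. This area lies between $2\pi(y_{\min}-s)$ and $2\pi(y_{\max}-s)$. Hence $y_{\min}\le0\le y_{\max}$.

Integrating (1), and using $By_{\max}\le\mu$, we get
$$2\pi K\ge\int_0^{2\pi}b|z'|\,d\alpha\ge2\int_{y_{\min}}^{y_{\max}}(\mu-Bs)\,ds\ge2\mu|y_{\min}|+By_{\min}^2+\mu y_{\max}.$$
Now use $\mu\ge a$, $By_{\max}^2\le\mu y_{\max}$ and $|\theta_\alpha|\le K+b|z'|$. ∎

**Lemma 6.** *If $r\le r_*$ and $y_0=\operatorname{Im}z(\zeta)$, then $P[(y-y_0)^2](\zeta)\le Cd(\zeta)^{1/2}$.*

*Proof.* Let $\Omega=z(D^*)$. Define the *height* of a point as its imaginary part, after reflecting the point if it lies below the bed. By conformal invariance, the quantity to be bounded is $\mathbb E(Y-y_0)^2$. Here $Y$ is the height at which Brownian motion started at $z(\zeta)$ exits $\Omega$. By (T1) and (T2),
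$$\mathbb P(|Y-y_0|\ge s)\le C(d/s)^{1/2}.$$

By (5) and the maximum principle, $y_0\in[y_{\min}-C,y_{\max}]$. By periodicity, every point with height in this interval is within distance $C$ of $\partial\Omega$. So (T2) gives a constant $R_0$ such that, from any such point, the motion travels distance $R_0$ before exiting with probability at most $1/2$.

Apply the strong Markov property at the successive levels $y_0\pm1,\ y_0\pm(1+R_0),\dots$ that lie in this interval. This gives
$$\mathbb P(|Y-y_0|>1+jR_0)\le Cd^{1/2}2^{-j}.$$
Integrating the two tail bounds against $2s\,ds$ proves the lemma. ∎

Define $T=Pt$, so that $|T|\le1$. On $\mathbb R$ define $Q=y\eta_\beta-V_\beta$. By Jensen's inequality $V-\eta^2/2\ge0$, with equality on $\mathbb R$. Therefore
$$Q\ge0.$$
In deep water this is Toland's commutator inequality; see [H+, §2].

**Lemma 7.** *Let $E=ar|w|$ and $\delta=A(r+d)+d^{1/2}$. For $r\le\min(r_*,1/A)$,*
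$$E\le2+C\delta,\tag{7}$$
$$rT_\alpha=iar\bar w+iBr\,PQ+O(\delta).\tag{8}$$

*Proof.* By Lemma 5, $\mu+B\|y\|\le CA$ and $B\|y\|^2\le CA^2$. By (5), $r|\nabla\eta|\le d+Cr$.

Fix $\zeta$ and let $y_0=\operatorname{Im}z(\zeta)$. The function $V-y_0\eta+y_0^2/2=\frac12P[(y-y_0)^2]$ is harmonic and nonnegative. Its gradient at $\zeta$ is therefore at most $2/r$ times its value. Lemma 6 gives
$$Br|\nabla V|\le B|y_0|(d+Cr)+Cd^{1/2}\le C\delta.\tag{9}$$

The real part of (6) integrates to $a\operatorname{Im}Z=\cos\theta-\mu y+By^2/2+\text{const}$ on $\mathbb R$. Thus
$$aP(\operatorname{Im}Z)=\operatorname{Re}T-\mu\eta+BV+\text{const}.$$
Take gradients. Since $|\nabla\operatorname{Im}Z|=|w|$ and $r|\nabla\operatorname{Re}T|\le2$, (5) and (9) yield (7).

On $\mathbb R$, (5) gives $z'=\eta_\beta+iy_\alpha+O(1)$. Hence
$$yz'=Q+V_\beta+iV_\alpha+O(\|y\|).$$
Insert this in (6) and apply $rP$. By (5), the error in (8) is at most
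$$C\big(ar^2+\mu(d+r^2)+Br|\nabla V|+B\|y\|^2r^2+B\|y\|r\big)\le C\delta.\qquad∎$$

## 4. The velocity is bounded above

The idea is that a point of very high speed would force the fluid domain to look like a slit plane at some scale. The momentum flux near the tip of a slit diverges logarithmically, whereas the force of surface tension is bounded.

**Proposition 8.** *We have $u\le C$.*

*Proof.* It suffices to prove $K\le C(1+a)$. For $a\ge1$ this is the claim. For $a\le1$ it gives $u(\alpha)\le u(\alpha-ir_*)+Kr_*\le C$, by Lemma 5 and (4). The bound extends to $D$ because $u=Pu$.

Suppose instead that $K/(1+a)\to\infty$ along a sequence of physical waves. We suppress the index and pass to subsequences freely. Translate so that $u|_{\mathbb R}$ is largest at $0$. Put $\ell=1/K$ and $R=(A\ell)^{-1/2}$. Then
$$A\ell\to0,\qquad R\to\infty,\qquad AR\ell\to0.$$

*Step 1: a scale at which (3) is almost an equality.* Since $u_\beta\le K$, we have $u(-i\ell)\ge u(0)-1$. That is, $E(-i\ell)\ge1/e$. By (3),
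$$r\partial_r\log E=1-\operatorname{Re}p\ge-Cr.$$
So eventually $E(-ir)\ge1/3$ for all $r\in[\ell,R\ell]$. On this segment $d=ar^2/E\le r$ eventually, and hence $\delta\to0$ uniformly. By (7), $E\le3$ there. Consequently
$$\int_\ell^{R\ell}\big(1-\operatorname{Re}p(-ir)\big)\frac{dr}r\le\log9.$$
Choose $\rho\in[\ell,R\ell]$ with $\operatorname{Re}p(-i\rho)\ge1-\log9/\log R$. Then (3) forces $p(-i\rho)\to1$.

*Step 2: the limit is a slit map.* The maps
$$\Phi(\zeta)=\frac{z(\rho\zeta)-z(-i\rho)}{\rho z'(-i\rho)}$$
are univalent on domains exhausting the lower half-plane. They satisfy $\Phi(-i)=0$, $\Phi'(-i)=1$ and $\Phi''(-i)=ip(-i\rho)\to i$. By (T1), they converge locally uniformly to a univalent $\Phi_\infty$, and
$$\Phi_\infty\Big(-i\frac{1+\xi}{1-\xi}\Big)=-2i(\xi+2\xi^2+\cdots).$$
The equality case in (T1) gives $\Phi_\infty(\zeta)=\frac i2(\zeta^2+1)$. Since $1/3\le E(-i\rho)\le3$, it follows that
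$$a\rho\,w(\rho\zeta)\to\gamma/\zeta\quad\text{locally uniformly, for some }\gamma\in\mathbb C\setminus\{0\}.$$
Moreover $d(\rho\zeta)=|\operatorname{Im}\zeta|\,|\Phi'(\zeta)|\,d(-i\rho)$, so $\delta(\rho\zeta)\to0$ locally uniformly.

*Step 3: momentum balance fails.* Fix $s_1<s_2$, and integrate (8) along the segment $\rho(s-i)$, $s_1\le s\le s_2$. This gives
$$T(\rho(s_2-i))-T(\rho(s_1-i))=i\bar I+iq+o(1),\qquad I=\gamma\int_{s_1}^{s_2}\frac{ds}{s-i},$$
where $q\ge0$ because $Q\ge0$. Since $|T|\le1$, we obtain
$$|\operatorname{Im}I|\le2,\qquad\operatorname{Re}I\le2.$$
As $S\to\infty$, the intervals $(0,S)$ and $(-S,0)$ give $I=\gamma\log S+O(1)$ and $I=-\gamma\log S+O(1)$, respectively. Hence $\gamma=0$, a contradiction. ∎

Combining Proposition 8 with Lemma 5 gives
$$K\le Ca,\qquad\|y\|\le C,\qquad 0<b\le C(1+a),\qquad\int_0^{2\pi}|\theta_\alpha|\,d\alpha\le Ca.\tag{10}$$

## 5. The velocity is bounded below

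**Proposition 9.** *We have $u\ge-C$.*

*Proof.* Translate so that $\min_{\mathbb R}u=u(0)=-m$, where $m\ge0$. By (10), we can fix a constant $c_0\in(0,r_*]$ such that $r_0=c_0/(1+a)$ satisfies $b\le1/r_0$. Put $r_1=r_0e^{-m}$.

By (1) and the maximum principle, $u_\beta\ge-1/r_1$ in $D$. So $u(-ir_1)\le1-m$. Together with Proposition 8, this gives
$$d(-ir_1)\ge r_0/e,\qquad d(-ir_0)\ge r_0/C.$$

We next interpolate between these two scales. The function $J=K-u_\beta$ is harmonic and nonnegative in $D$. Harnack's gradient inequality, in the disc of radius $2r_*$ tangent to $\mathbb R$ at $0$, gives
$$|\nabla J(-ir)|\le\frac{4r_*}{r(4r_*-r)}J(-ir)\le\Big(\frac1r+\frac1{r_*}\Big)J(-ir)\qquad(r\le r_*).$$
Thus $re^{r/r_*}J(-ir)$ is nondecreasing in $r$. For $r\le r_0$, the quantity $rJ=Kr-\operatorname{Re}p$ is bounded, and
$$r\partial_r\log d=1+Kr-rJ=1-re^{r/r_*}J+O(r/r_0).$$
So on $(0,r_0]$, the function $\log d(-ir)$ differs by at most $C$ from a concave function of $\log r$. Therefore $d(-ir)\ge r_0/C$ throughout $[r_1,r_0]$. Since $\log(r_0/r_1)=m$,
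$$r_0m\le C\int_0^{r_0}|z'(-ir)|\,dr,\qquad r_0^2m\le C\int_0^{r_0}r|z'(-ir)|^2\,dr.\tag{11}$$

By (10) and $\mu\ge a$, there is a constant $a_1\ge1$ such that $b\ge a/2$ whenever $a\ge a_1$.

*Case $a\le a_1$.* Apply the sub-mean-value inequality on the discs of radius $r/2$ centred at $-ir$. It bounds the second integral in (11) by
$$C\iint_{|\alpha|<\pi,\ 0<r<2r_*}|z'|^2.$$
The map $z$ sends this rectangle injectively into the cylinder $\mathbb C/2\pi\mathbb Z$. By (5) and (10), the image lies in $|\operatorname{Im}z|\le C$, so its area is at most $C$. As $r_0\ge1/C$ in this case, $m\le C$.

*Case $a\ge a_1$.* At the point $-ir_0$, (1), (3) and (5) give
$$\tfrac a2P|z'|\le P(be^{-u})\le K-P(u_\beta)\le K+C/r_0\le Ca.$$
Let $\varphi$ map the unit disc conformally onto $D^*$, with $\varphi(0)=-ir_0$ and $\varphi(1)=0$. For $0\le\xi<1$ we have $\varphi(\xi)=-ir$, where
$$s(r)=s(r_0)\frac{1-\xi}{1+\xi},\qquad s(r)=\frac{4h}\pi\tan\frac{\pi r}{4h},$$
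and $s(r)=r$ if $h=\infty$. So $|\varphi'|\le Cr_0$ on $[0,1)$. Applying (T3) to $z'\circ\varphi$ gives
$$\int_0^{r_0}|z'(-ir)|\,dr\le Cr_0\,(P|z'|)(-ir_0)\le Cr_0.$$
By (11), again $m\le C$. ∎

Propositions 8 and 9, with (1) and (10), prove **Theorem 2**.

## 6. The speed is bounded on each component

We show that fast waves have a nodal count that is locally constant and tends to infinity with $\lambda$. The Hamiltonian identity and the use of Hopf's lemma below follow ideas of Cabré and Solà-Morales [CSM].

**Lemma 10.** *Let $F(v)=\varepsilon^{-2}(\cosh\varepsilon v-1)$ with $\varepsilon\ge0$, read as $v^2/2$ when $\varepsilon=0$. Let $v\not\equiv0$ be harmonic in the lower half-plane and $C^1$ up to the boundary. Suppose that $v$ and $\nabla v$ are bounded and that $v_\beta=F'(v)$ on $\mathbb R$. Then*
$$\mathcal H[v]=F(v(\alpha,0))-\frac12\int_{-\infty}^0(v_\beta^2-v_\alpha^2)\,d\beta$$
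*is a positive constant. Moreover, $v|_{\mathbb R}$ changes sign and has only simple zeros.*

*Proof.* In this proof $P$ is the half-plane Poisson extension. Since $|\nabla v|\le C/(1+r)$, the function
$$W(\alpha,\beta)=\frac12\int_{-\infty}^\beta(v_\beta^2-v_\alpha^2)$$
is well defined, and $|W|\le C/(1+r)$. Differentiation gives $W_\beta+iW_\alpha=\frac12(v_\beta+iv_\alpha)^2$. So $W$ is harmonic and $C^1$ up to $\mathbb R$, where $W_\alpha=\partial_\alpha F(v)$. Hence $\mathcal H$ is constant and
$$W+\mathcal H=P[F(v)].$$
Letting $r\to\infty$ shows that $\mathcal H=\lim P[F(v)]\ge0$.

Suppose $\mathcal H=0$. Then $P(v^2)\le C/r$, so $|\nabla v|\le Cr^{-1}P|v|\le Cr^{-3/2}$, and $W=O(r^{-2})$. But $F(v)$ is nonnegative and not identically zero, so $\liminf_{r\to\infty}rP[F(v)](-ir)>0$. This is a contradiction, so $\mathcal H>0$.

If $v$ did not change sign, then $P[F(v)]\le CP|F'(v)|=C|v_\beta|\to0$ as $r\to\infty$. This contradicts $\mathcal H>0$.

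At a zero of $v$ on $\mathbb R$, the positive harmonic function $W+\mathcal H$ vanishes. Hopf's lemma gives $W_\beta<0$ there, so $v_\alpha\ne0$. ∎

Put $U=u-\frac12\log\nu$ and $\Lambda=\lambda\sqrt\nu$. Since $\mu=a\nu$, equation (1) becomes
$$U_\beta=\Lambda\sinh U+B\nu^{-1/2}ye^{-U}\quad\text{on }\mathbb R.\tag{12}$$

**Proposition 11.** *There are $\lambda^*$ and $R^*$ with the following property. For every non-flat physical wave with $\lambda\ge\lambda^*$, the zeros of $U|_{\mathbb R}$ are simple, and every interval of length $R^*/\lambda$ contains one.*

*Proof.* Take any sequence of non-flat physical waves with $\lambda\to\infty$, and any points $\alpha_n\in\mathbb R$. Let $\varepsilon=\max|U|$. By Theorem 2, $0<\varepsilon\le C$. The function $y$ has a zero, $|y_\alpha|\le C|\theta|$, and $\|\theta\|_{L^2}\le\|U\|_{L^2}$. Hence
$$\|y\|_{H^1}\le C\varepsilon.\tag{13}$$

The functions $v_n(\zeta)=\varepsilon^{-1}U(\alpha_n+\zeta/\Lambda)$ are harmonic and bounded by $1$ on $\Lambda D^*$. On $\mathbb R$ they satisfy
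$$\partial_\beta v_n=\frac{\sinh\varepsilon v_n}{\varepsilon}+\frac B{\Lambda\sqrt\nu}\,\frac{y(\alpha_n+\alpha/\Lambda)}\varepsilon\,e^{-\varepsilon v_n}.$$
By (13), the factor $y/\varepsilon$ is bounded in $C^{1/2}$. Local Neumann estimates therefore bound $v_n$ uniformly, first in $C^{1/2}$ and then in $C^{1,1/2}$. With interior estimates, this gives $|\nabla v_n|\le C/(1+r)$ on $\Lambda D$. Along a subsequence, $\varepsilon$ converges and $v_n\to v$ in $C^1_{\rm loc}$ of the closed half-plane. Either $v=0$, or $v$ is as in Lemma 10.

We claim that $v\ne0$ for every choice of the points $\alpha_n$. Define
$$\mathcal H_n(\alpha)=\frac1{\varepsilon^2}\Big(\cosh U(\alpha,0)-1-\frac1{2\Lambda}\int_{-h}^0(U_\beta^2-U_\alpha^2)\,d\beta\Big).$$
By dominated convergence, $\mathcal H_n(\alpha_n)\to\mathcal H[v]$, where $\mathcal H[0]=0$. By (12), and because $U_\beta=0$ at $\beta=-h$,
$$\mathcal H_n'=\frac{U_\alpha}{\varepsilon^2}\Big(\sinh U-\frac{U_\beta}\Lambda\Big)=\frac{B}{\varepsilon^2\Lambda\sqrt\nu}\;y\,\partial_\alpha(e^{-U}-1).$$
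Integrate by parts over any subinterval of a period and use (13). This shows that the periodic function $\mathcal H_n$ has oscillation at most $C/\Lambda$.

Now repeat the construction at points where $|U|=\varepsilon$, along a further subsequence. The resulting limit $\tilde v$ satisfies $|\tilde v(0)|=1$. Hence $\mathcal H[v]=\mathcal H[\tilde v]>0$, which proves the claim.

If the proposition failed, we could choose a sequence with $\lambda\to\infty$ in which the $\alpha_n$ are either multiple zeros or midpoints of zero-free intervals of length $n/\lambda$. The limit $v$ would then have a multiple zero or fail to change sign. Both contradict Lemma 10. ∎

**Proof of Theorem 3.** We first show that $\mathcal S\cap\{\lambda\le\bar\lambda\}$ is compact for every $\bar\lambda$. By Theorem 2 and compactness of $G$, any sequence in this set has a convergent subsequence. The limit solves (1) with $\lambda\ge0$, and its map $z$ is univalent. If $\lambda=0$, then $\theta=0$ by (10). If $\theta=0$, then (2) and the implicit function theorem force $\lambda=\lambda_j>0$ for some $j$. So the limit lies in $\mathcal S$.

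Let $\mathcal C$ be a component of $\mathcal S$. Enlarge $\lambda^*$ so that $\mathcal C$ has a point with $\lambda<\lambda^*$. Since $\lambda_j$ eventually increases strictly to infinity, we may also assume that each bifurcation value $\lambda_j\ge\lambda^*$ has a unique index $j$.

On $\mathcal S\cap\{\lambda\ge\lambda^*\}$, let $N$ be the number of zeros of $U$ per period, with $N(0,\lambda_j)=2j$. By Proposition 11, $N$ is locally constant at non-flat waves, and $N\to\infty$ uniformly as $\lambda\to\infty$.

The function $N$ is also locally constant at $(0,\lambda_j)$. Indeed, suppose non-flat waves converge to this point. Then $\theta=G(\theta,\lambda)$ implies that a subsequence of $\theta/\|\theta\|_{H^1}$ converges in $H^2$ to a nonzero element of the kernel given by (2). Hence $U/\|\theta\|_{H^1}$ converges in $C^1$ to a nonzero multiple of some $\cos(j\alpha+\phi)$, which has $2j$ simple zeros.

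Let $N_0$ bound $N$ on the compact set $\mathcal S\cap\{\lambda=\lambda^*\}$. The set $\{\lambda\ge\lambda^*,\ N>N_0\}$ is open and closed in $\mathcal S$, so it is disjoint from $\mathcal C$. Hence $\lambda$ is bounded on $\mathcal C$, and $\mathcal C$ is compact. ∎

## 7. Proof of Theorem 1

**Contact occurs.** By Theorem 3, $\overline{\mathcal C_k}$ is a compact subset of $\mathcal S$. Suppose it contains no touching wave. Then $\mathcal C_k=\overline{\mathcal C_k}$ is compact.

We use the standard device of restricting to a fixed-point subspace of the symmetry group. Let $n$ be the largest index with $(0,\lambda_n)\in\mathcal C_k$, and restrict $G$ to $X_n$. By maximality, $\lambda_{jn}\ne\lambda_n$ for all $j\ge2$. So by (2), exactly one simple eigenvalue crosses zero at $\lambda_n$ in $X_n$.

Apply (T4) on the open set
$$\mathcal O=\{\theta\in X_n:\ z\text{ is injective on }\overline D\}\times(0,\infty).$$
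The resulting component is a closed subset of $\mathcal C_k$, hence compact. It therefore contains another flat point. By (2), this point is $(0,\lambda_{jn})$ for some $j\ge2$, which contradicts the choice of $n$. Thus $\overline{\mathcal C_k}$ contains a touching wave.

**The path.** The map $G$ is analytic, and $I-G_\theta$ is Fredholm. By Lyapunov–Schmidt reduction, the set of symmetric solutions is locally homeomorphic to a finite-dimensional real-analytic set. Near $(0,\lambda_j)$, deleting the other flat states leaves a semianalytic set. By (T5), the set of symmetric solutions and $\mathcal S_e$ are both locally path connected. In particular, $\mathcal C_k$ is path connected.

Join $(0,\lambda_k)$, within $\mathcal C_k$, to a point close to the touching wave. Continue to the touching wave by a path of nearby symmetric solutions, and stop at the first solution that is not embedded. By Lemma 4, this solution is physical, overhangs, and encloses a bubble. Overhanging is an open condition. This proves statements 1–3.

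**Avoiding flat states.** Suppose the $\lambda_j$ are pairwise distinct. We may take the path to be injective, so that it meets finitely many flat states. Near such a state $(0,\lambda_j)$, the Crandall–Rabinowitz theorem [CR] shows that $\mathcal S_e$ is a single curve $(\theta_s,\lambda(s))$, parametrized by the coefficient $s$ of $\sin j\alpha$. The same theorem applies in $X_j$, so uniqueness gives
$$\theta_s\in X_j,\qquad\theta_{-s}=\theta_s(\cdot+\pi/j),\qquad\lambda(-s)=\lambda(s).$$
Replace each passage from $\theta_s$ to $\theta_{-s}$ by the translates $\theta_s(\cdot+\tau)$, $0\le\tau\le\pi/j$. These waves are embedded and non-flat. ∎
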